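\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{times}
\renewcommand{\bar}{\overline}
\renewcommand{\hat}{\widehat}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\res}{res}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Curves, functional equations and a converse to Tate's thesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} \noindent A curve over a finite field is known to be determined, up to Frobenius twist, by its Dirichlet $L$-series. We answer the complementary question of \emph{which} families of series occur in this way. Consider Euler products over an abstract set of primes, indexed by the characters of an abelian group. Suppose that they satisfy functional equations $T \leftrightarrow 1/qT$ for a real number $q>1$, with root numbers that are products of arbitrary local constants. We prove that such a family obeys a class number inequality. If the modulus is large and is not concentrated at a few primes, then equality holds exactly when $q$ is a prime power and the family consists of the ray class $L$-series of a curve over $\F_q$. In this setting, the Euler product, the functional equation and the class number formula therefore imply the Riemann hypothesis. The result is a counterpart for curves of Honda's existence theorem for abelian varieties. No field is given in advance: the proof turns the functional equations into a Poisson summation formula on a finite monoid, and obtains addition from the positivity of the terms in that formula.
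\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a curve (always smooth, projective and geometrically connected) of genus $g$ over $\F_q$, with zeta function $P(T)/(1-T)(1-qT)$. For abelian varieties, Tate \cite{Tate} showed that the Frobenius polynomial determines the isogeny class, and Honda \cite{Honda} found which polynomials occur. Cornelissen \cite{C} proved a counterpart of Tate's theorem for curves: the family of all Dirichlet $L$-series determines $X$ up to \emph{Frobenius twist}, that is, as a scheme. A counterpart of Honda's theorem has been missing. The possible $P$ are known for $g\leq 2$ \cite{HNR}, but \emph{the formal properties of a zeta function do not force it to come from a curve}. For instance,
\begin{equation}\label{fake} \frac{(1+2T)(1+3T)}{(1-T)(1-6T)} \end{equation}
has an Euler product and the functional equation of an elliptic curve over a ``field with six elements'', and it violates the Riemann hypothesis.

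We show that the formal properties of a family of $L$-series do characterize curves. Fix a real number $q>1$. A \emph{class system} consists of
\begin{itemize}
\item an abelian group $G$, written multiplicatively, and a surjective homomorphism $\deg\colon G \to \Z$ with finite kernel $G^0$;
\item a set of \emph{primes} $v$, each with a class $[v]\in G$ of degree $d_v\geq 1$, finitely many of each degree;
\item a \emph{modulus} $\fm=\sum_{v\in S} n_v v$, where $S$ is a finite set of primes and $n_v\geq 1$, and for each $v \in S$ a chain of subgroups $G^0\supseteq U_v=U_v^0\supseteq U_v^1\supseteq\dots\supseteq U_v^{n_v}=1$.
\end{itemize}
Put $U_v=1$ for $v\notin S$. For a character $\eta$ of $U_v$, let $f(\eta)$ be the least $j$ such that $\eta$ is trivial on $U_v^j$. For a unitary character $\chi$ of $G$, with restrictions $\chi_v$ to $U_v$, define
$$ L(\chi,T)=\prod_{v \colon \chi_v=1}\left(1-\chi([v])T^{d_v}\right)^{-1}. $$
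We consider two conditions.
\begin{enumerate}
\item[(L1)] $L(\chi,T)$ is a polynomial if $\chi$ is non-trivial on $G^0$, and $L(1,T)=P(T)/(1-T)(1-qT)$ for a polynomial $P$.
\item[(L2)] There are an integer $g$, a class $\kappa\in G$ of degree $2g-2$, and complex numbers $\varepsilon_v(\eta)$, indexed by $v\in S$ and the characters $\eta$ of $U_v$, with $\varepsilon_v(1)=1$, such that for all $\chi$
$$ L(\chi,T)=q^{g-1}\chi(\kappa)T^{2g-2}\prod_{v\in S}\varepsilon_v(\chi_v)\left(\chi([v])T^{d_v}\right)^{f(\chi_v)}\cdot L(\bar\chi,1/qT). $$
\end{enumerate}
They imply $P(T)=q^gT^{2g}P(1/qT)$, so that $2g=\deg P\geq 0$.

A curve $X$ over $\F_q$ with an effective divisor $\fm$ gives a class system. Here $G=\Pic(X,\fm)$ is the ray class group, i.e., the group of line bundles with a trivialization along $\fm$. The primes are the closed points, $[v]$ is the idele class of a uniformizer at $v$, and $U_v^j$ is the image of the $j$-th unit group. Conditions (L1) and (L2) hold by Tate's thesis (\cite{Thesis}; \cite{BNT}, Ch.~VII), and the $\varepsilon_v$ are Gauss sums. We say that a class system \emph{comes from} $(X,\fm)$ if it is isomorphic to this one, for some choice of uniformizers.

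For any class system, put $U=\prod_{v\in S}U_v$. Let $W$ be the kernel of the product map $U\to G^0$, let $w=|W|$, and let $h$ be the order of the cokernel. Write
$$ q_v=q^{d_v},\quad N_v=n_vd_v,\quad N=\sum_{v\in S}N_v,\quad \delta=\max_{v\in S}N_v,\quad \Phi=\prod_{v\in S}(q_v-1)q_v^{n_v-1}, $$
and let $r=P(1)/(q-1)$ be the residue of $L(1,T)$ at $T=1$. For a curve with $|S|\geq 2$, we have $|U|=\Phi$ and the class number formula $h/w=r$.

\begin{theorem}\label{lser}
A class system with $|S|\geq 3$ that satisfies \textup{(L1)} and \textup{(L2)} obeys the inequality
\begin{equation}\label{ineq} \frac{h}{w}\leq r\,\sqrt{\frac{\Phi}{|U|}}. \end{equation}
Suppose moreover that $N\geq 12g+4\delta$. Then equality holds in \eqref{ineq} if and only if $q$ is a prime power and the system comes from a curve $X$ of genus $g$ over $\F_q$ with an effective divisor $\fm$. The pair $(X,\fm)$ is unique up to Frobenius twist.
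\end{theorem}

Call a system \emph{extremal} if $|S|\geq 3$, conditions (L1) and (L2) hold, and \eqref{ineq} is an equality. The theorem says that \emph{curves are the extremal solutions of the functional equation}. Nothing is assumed about the orders or structure of the individual groups $U_v^j$, the values of the $\varepsilon_v$, or the zeros of the series. Every curve has moduli with $N\geq 12g+4\delta$: take five closed points, with multiplicities that make all $N_v$ equal and large. Together with Weil's theorem on the zeros of $L$-series of curves, this gives:

\begin{corollary}
For an extremal system with $N\geq 12g+4\delta$, all zeros of all $L(\chi,T)$ lie on the circle $|T|=q^{-1/2}$. A polynomial is the numerator of the zeta function of a curve over a field with $q$ elements if and only if it is the polynomial $P$ of such a system.
\end{corollary}

Neither ramification nor extremality can be omitted. Let $q=6$ and $G=\Z\times G^0$, with $G^0$ cyclic of order $12$. There are unique integers $a_n(c)$ such that, in $\Z[G^0][[T]]$,
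$$ 1+\sum_{n\geq1}\sum_{c\in G^0}\frac{6^n-1}{5}\,c\,T^n=\prod_{n \geq 1}\prod_{c\in G^0}(1-c\,T^n)^{-a_n(c)}. $$
Put $M_n=6^n+1-(-2)^n-(-3)^n$. Taking logarithms gives $\sum_{d\mid n}d\sum_{b^{n/d}=c}a_d(b)=M_n/12$. Hence $a_1(c)=1$ and $a_2(c)\in\{0,1\}$. Since $M_n/12\geq M_1+\dots+M_{\lfloor n/2\rfloor}$ for $n\geq3$, all $a_n(c)$ are non-negative. Take $a_n(c)$ primes of class $(n,c)$. The resulting system has modulus $0$, zeta function \eqref{fake} and class number $h=P(1)$, and it satisfies (L1) and (L2) with $g=1$. These conditions persist if we give it an arbitrary modulus with all $U_v=1$.

We deduce Theorem \ref{lser} from a statement about finite monoids. For $v\in S$, let $O_v$ be the commutative monoid of symbols $u\pi_v^j$ with $u\in U_v$ and $j\geq0$. For $j<n_v$ the element $u$ is taken modulo $U_v^{n_v-j}$, and all symbols with $j\geq n_v$ are identified with a single element $0$. Let $\nu_v$ be the $U_v$-invariant probability measure for which $\pi_v^jO_v$ has mass $q_v^{-j}$ $(0\leq j\leq n_v)$. Put $O=\prod O_v$ and $\nu=\prod\nu_v$. The space $G\times_UO$ is an abstract, finite level form of the dynamical system used in \cite{C}.

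A \emph{section} is a pair $\sigma=(u,E)$, where $u\in U$ and $E=\sum E_vv$ is an effective divisor, i.e., a finite formal sum of primes. Sections form a monoid, and each has a \emph{class} and a \emph{residue}:
$$ [\sigma]=\prod_{v\in S}u_v\cdot[E]\in G,\mbox{ where }[E]=\prod_v[v]^{E_v};\qquad \res\sigma=(u_v\pi_v^{E_v})_{v\in S}\in O. $$
For a curve, $O$ is the ring of functions on $\fm$ with its addition forgotten. The sections of class $a$ are then the non-zero global sections of the line bundle $a$, and $\res$ is restriction to $\fm$.

We give the missing zero section a real weight $z\geq0$. Thus, let $\mu_a(x)$ be the number of sections of class $a$ and residue $x$, increased by $z$ if $x=0$. We say that the system \emph{satisfies Poisson summation}, with weight $z$ and genus $g\in\Z_{\geq0}$, if there are a class $\omega$ of degree $2g-2+N$ and functions $\psi_v\colon O_v\to\C$ with $\psi_v(0)=1$ such that, with $\psi=\prod\psi_v$,
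\begin{align}
\int\psi_v(xy)\,\bar{\psi_v(x'y)}\,d\nu_v(y)&=\frac{\mathbf{1}_{x=x'}}{q^{N_v}\nu_v(x)} &&(x,x'\in O_v), \tag{P1}\\
q^N\nu(y)\sum_{x\in O}\mu_a(x)\psi(xy)&=q^{\deg a+1-g}\mu_{\omega/a}(y) &&(a\in G,\ y\in O). \tag{P2}
\end{align}

\begin{theorem}\label{main}
A class system with $|S|\geq3$ that satisfies Poisson summation with weight $z$ and genus $g$ has $|U|\leq z^2\Phi$. If equality holds and $N\geq 12g+4\delta$, then $q$ is a prime power and the system comes from a pair $(X,\fm)$ of genus $g$ over $\F_q$, which is unique up to Frobenius twist.
\end{theorem}

The next section derives Theorem \ref{lser} from this by running Tate's computation backwards. In Section \ref{add}, the fact that $\mu_\omega\geq0$ yields the inequality and, in the case of equality, a ring structure on $O$. This allows us to add sections of degree less than $N$, and in Section \ref{curve} we construct $X$ from these. The final section characterizes the family of all Dirichlet $L$-series of a curve.

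Earlier work on recovering curves from $L$-series is about uniqueness: it compares two objects that are already known to be geometric. This applies to \cite{C}, to its extension to all global fields by Cornelissen, de Smit, Li, Marcolli and Smit \cite{CdS}, and to the theorems of Booher and Voloch \cite{BV} and of Castle, Dan-Cohen and Hasson \cite{CDH}. The last two use one modulus over all constant field extensions and build on work of Zilber \cite{Zilber}. The uniqueness in Theorem \ref{lser} is a by-product in the same spirit; our concern is existence. Converse theorems such as Weil's \cite{Weil} are existence theorems, but over a global field that is given. The axiomatic descriptions of global fields by Artin and Whaples \cite{AW} and Iwasawa \cite{Iwasawa} also presuppose addition. Hilberdink and Lapidus \cite{HL} asked which systems of Beurling primes have a zeta function with a functional equation, and Theorem \ref{lser} can be read as an answer to a version of that question with characters, for norms that are powers of $q$.

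The closest result that we know is of a local nature. Snowden \cite{Snowden} showed that a function on pairs of characters of a non-trivial finite abelian group which obeys three identities of Jacobi sums comes from a finite field. There, associativity of addition is encoded in one of the assumed identities. Here no such identities between local constants are assumed, and they follow from global positivity.

Two questions remain open. The factorization of the root number in (L2) is essential to our proof. We do not know whether it can be dropped, as Booker \cite{Booker} did for the root numbers in Weil's theorem. We also do not know whether a modulus of degree independent of $g$ would suffice.

\section{From Theorem \ref{main} to Theorem \ref{lser}}

\begin{theorem}\label{poisson}
A class system that satisfies \textup{(L1)} and \textup{(L2)} satisfies Poisson summation with weight $z=rw/h$, genus $g$, and $\omega=\kappa[\fm]$.
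\end{theorem}

\noindent \emph{Proof.}\
The series $L(1,T)$ has non-negative coefficients, so $P\geq0$ on $[0,1/q]$. Thus $P(1)=q^gP(1/q)\geq0$ and $z\geq0$. On the circle $|T|=q^{-1/2}$, the two $L$-values in (L2) are complex conjugates, so $\prod_v|\varepsilon_v(\chi_v)|\,q_v^{-f(\chi_v)/2}=1$ for all $\chi$. Every character of $U_v$ extends to $G$, so no $\varepsilon_v(\eta)$ is zero. After rescaling them by positive numbers, which preserves (L2), we may assume that $|\varepsilon_v(\eta)|=q_v^{f(\eta)/2}$.

We first work at one prime $v\in S$. Put $Q=q_v$, $n=n_v$ and $\tau_v(\eta)=Q^{f(\eta)}/\varepsilon_v(\eta)$. Define $\psi_v(0)=1$ and
$$ \psi_v(u\pi_v^{n-j})=\frac{1}{(Q-1)Q^{j-1}}\Big(\sum_{f(\eta)=j}\tau_v(\eta)\bar\eta(u)-\mathbf{1}_{j=1}\Big)\qquad(1\leq j\leq n). $$
For a function $\phi$ on $O_v$, put $\hat\phi(y)=Q^n\int\phi(x)\psi_v(xy)\,d\nu_v(x)$. The functions on $O_v$ have the following basis $\phi_{j,\eta}$, where $0\leq j\leq n-f(\eta)$. For $\eta\neq1$, the function $\phi_{j,\eta}$ is supported on $U_v\pi_v^j$ and sends $u\pi_v^j$ to $\eta(u)$. The function $\phi_{j,1}$ is the indicator of $\pi_v^jO_v$. We claim that
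\begin{equation}\label{local} \hat\phi_{j,\eta}=Q^i\,\tau_v(\eta)\,\phi_{i,\bar\eta},\mbox{ where }i=n-f(\eta)-j. \end{equation}
For $\eta\neq1$ this follows from orthogonality of characters, since $\bar\eta$ occurs in $\psi_v$ only on the orbit $U_v\pi_v^{n-f(\eta)}$. For $\eta=1$, the value $\hat\phi_{j,1}(u\pi_v^l)$ is $Q^{n-j}$ times the mean of $\psi_v$ over $\pi_v^{j+l}O_v$. This mean is $1$ if $j+l\geq n$. Otherwise it vanishes, because the point $0$ contributes $Q^{-n}$ to the integral, the orbit $U_v\pi_v^{n-1}$ contributes $-Q^{-n}$, and the other orbits contribute nothing. This proves \eqref{local}.

Basis functions with different $\eta$ are orthogonal in $L^2(\nu_v)$. The inner product of $\phi_{j,\eta}$ and $\phi_{j',\eta}$ is $\mathbf{1}_{j=j'}(1-Q^{-1})Q^{-j}$ if $\eta\neq1$, and $Q^{-\max(j,j')}$ if $\eta=1$. So by \eqref{local}, the map $\phi\mapsto\hat\phi$ multiplies inner products by $Q^n$. Applied to indicators of points, this is (P1).

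We now use the product of these transforms on $O$. Let $\theta_\phi(a)$ be the sum of $\phi(\res\sigma)$ over the sections $\sigma$ of class $a$. Then (P2) is equivalent to the identity
\begin{equation}\label{theta} \theta_{\hat\phi}(a)-q^{\deg a+1-g}\theta_\phi(\omega/a)=z\left(q^{\deg a+1-g}\phi(0)-\hat\phi(0)\right) \end{equation}
for all $\phi$ and $a$. We may take $\phi=\prod\phi_{j_v,\eta_v}$, and we define $i_v$ as in \eqref{local}. Fix a class of degree one, and let $\chi$ run through the characters of $G$ that are trivial on it; these correspond bijectively to the characters of $G^0$. It suffices to check \eqref{theta} after multiplying by $\chi(a)$ and summing over the classes $a$ of a given degree $l$. The left side then becomes the coefficient of $T^l$ in $Z_1-Z_2$, where
$$ Z_1=\sum_a\theta_{\hat\phi}(a)\chi(a)T^{\deg a},\qquad Z_2=\sum_aq^{\deg a+1-g}\theta_\phi(\omega/a)\chi(a)T^{\deg a}. $$
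Summing first over the component $u$ of a section shows that both series vanish unless $\chi_v=\eta_v$ for all $v \in S$. In that case, with $y_v=\chi([v])T^{d_v}$, summing over $E$ gives
\begin{align*}
Z_1&=|U|\prod_{v\in S}\tau_v(\chi_v)(q_vy_v)^{i_v}\cdot L(\chi,T),\\
Z_2&=|U|\,q^{g-1}\chi(\kappa)T^{2g-2}\prod_{v\in S}(q_vy_v)^{n_v-j_v}\cdot L(\bar\chi,1/qT).
\end{align*}
By (L2), these are the expansions at $0$ and at $\infty$ of one rational function $Z$.

If $\chi\neq1$, then $Z_1=Z_2$ by (L1), and the right side of \eqref{theta} also sums to zero. If $\chi=1$ and some $\eta_v\neq1$, then $Z_1=Z_2=0$ and $\phi(0)=\hat\phi(0)=0$. In the remaining case, $\phi(0)=1$ and $\hat\phi(0)=\prod q_v^{i_v}$. The coefficient of $T^l$ in $Z_1-Z_2$ is then minus the sum of the residues of $Z(T)T^{-l-1}$ at $T=1$ and $T=1/q$. By the first formula the residue at $1$ is $|U|\,r\,\hat\phi(0)$, and by the second the residue at $1/q$ is $-|U|\,r\,q^{l+1-g}$. Since $|U|\,r=|G^0|\,z$, this proves \eqref{theta}. $\Box$

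\medskip

For $z=rw/h$, the inequality $|U|\leq z^2\Phi$ is \eqref{ineq}. As curves give equality, Theorem \ref{lser} follows from Theorems \ref{main} and \ref{poisson}.

\section{Recovering addition from positivity}\label{add}

In this section and the next, we fix a class system with $|S|\geq3$ that satisfies Poisson summation. For $A\subseteq S$, we write $O_A$, $\nu_A$, $\psi_A$ for the products over $v\in A$, and $N_A=\sum_{v\in A}N_v$.

\begin{lemma}\label{pos}
We have $|U|\leq z^2\Phi$. If equality holds, then $z=1$, and for every $v\in S$ the measure $\nu_v$ is uniform, $|O_v|=q^{N_v}$, and $|\psi_v|=1$ everywhere.
\end{lemma}

\noindent \emph{Proof.}\
Put $\alpha_A=\int|\psi_A|^2d\nu_A$. By (P1), $\alpha_A=1/(q^{N_A}\nu_A(1))$, and in particular $\alpha_S=|U|/\Phi$. Fix $v$ and a partition $S=\{v\}\sqcup A\sqcup B$ with $A$ and $B$ non-empty. The sections of class $1$ are the pairs $(c,0)$ with $c\in W$. So (P2) with $a=1$ shows that for every $\xi\in O_v$, the function
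\begin{equation}\label{kernel} K_\xi(x,y)=z+\sum_{c\in W}\psi_v(c_v\xi)\,\psi_A(c_Ax)\,\psi_B(c_By) \end{equation}
on $O_A\times O_B$ is real and non-negative. By (P1), $\psi_A(c_A\,\cdot)$ is orthogonal to $\psi_A(0\,\cdot)=1$, and likewise for $B$. Hence the integral of $K_\xi$ in either variable is $z$. The Cauchy--Schwarz inequality for the measure $K_\xi\,d\nu_Ad\nu_B$ gives
$$ \left|\iint K_\xi(x,y)\,\bar{\psi_A(x)}\,\bar{\psi_B(y)}\,d\nu_A(x)\,d\nu_B(y)\right|\leq z\sqrt{\alpha_A\alpha_B}. $$
By (P1), only the terms with $c_A=1$ and $c_B=1$ contribute on the left. For these $c=1$, because $U_v\to G$ is injective. So the left side is $\alpha_A\alpha_B|\psi_v(\xi)|$, and
$$ \alpha_A\alpha_B|\psi_v(\xi)|^2\leq z^2. $$
Integrating over $\xi$ gives $\alpha_S\leq z^2$. If equality holds, then $|\psi_v|$ is constant, hence equal to $\psi_v(0)=1$. Now (P1) gives $\nu_v(x)=q^{-N_v}$ for all $x$. As $v$ was arbitrary, $z^2=\alpha_S=1$. $\Box$

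\medskip

From now on we assume that $|U|=z^2\Phi$ and $N\geq12g+4\delta$. Let $\Gamma(a)$ be the set of sections of class $a$, together with an element $0$ of residue $0$. Put $C_a=\res\Gamma(a)\subseteq O$, so that $C_aC_b\subseteq C_{ab}$. Condition (P2) now reads
\begin{equation}\label{P} \sum_{\sigma\in\Gamma(a)}\psi(y\res\sigma)=q^{\deg a+1-g}\mu_{\omega/a}(y), \end{equation}
and $\mu_a(x)$ is the size of the fibre of $\res\colon\Gamma(a)\to O$ over $x$. A section has residue $0$ exactly when its divisor is at least $\fm$, so $\mu_a(0)=|\Gamma(a/[\fm])|$. Put $\kappa=\omega/[\fm]$ and $\ell(a)=\log_q|\Gamma(a)|$. For $y=0$, formula \eqref{P} is a Riemann--Roch theorem:
\begin{equation}\label{RR} \ell(a)-\ell(\kappa/a)=\deg a+1-g. \end{equation}
Since $\ell(a)=0$ for $\deg a<0$, we have $\ell(a)=\deg a+1-g$ for $\deg a>2g-2$.

\begin{lemma}\label{dual} Let $a\in G$.
\begin{enumerate}
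\item[\textup{(a)}] The mean of $\psi(y\res\sigma)$ over $\sigma\in\Gamma(a)$ is $1$ if $y\in C_{\omega/a}$, and $0$ otherwise. Hence $C_{\omega/a}=\{y\in O : \psi(xy)=1\mbox{ for all }x\in C_a\}$.
\item[\textup{(b)}] All fibres of $\res\colon\Gamma(a)\to C_a$ have $|\Gamma(a/[\fm])|$ elements. In particular, this map is bijective if $\deg a<N$.
\item[\textup{(c)}] If $v\in S$ and $\deg a\geq2g-1+N_v$, then $(\res\sigma)_v$ is uniformly distributed in $O_v$ as $\sigma$ runs through $\Gamma(a)$.
\end{enumerate}
\end{lemma}

\noindent \emph{Proof.}\
By \eqref{P}, $\mu_\omega(y)=q^{g-1}(1+\sum_{c\in W}\psi(cy))$. So (P1) gives
$$ \sum_y\mu_\omega(y)\,\bar{\psi(y)}=q^{g-1+N}=\sum_y\mu_\omega(y). $$
As $|\psi|=1$, this forces $\psi=1$ on $C_\omega$. If $y\in C_{\omega/a}$, then $yC_a\subseteq C_\omega$, so the mean in (a) is $1$. If not, the right side of \eqref{P} vanishes. This proves (a).

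By (a) and \eqref{P}, both applied to $\omega/a$, the function $\mu_a$ is constant on $C_a$. Since $0\in C_a$, this proves (b).

For (c), let $y\neq0$ have all its components outside $v$ equal to $0$. A section with residue $y$ has degree at least $N-N_v>\deg(\omega/a)$, so $y\notin C_{\omega/a}$. By (a), the distribution of $(\res\sigma)_v$ is orthogonal to $\psi_v(y_v\,\cdot)$ for every $y_v\neq0$. Together with the constant $1$, these functions form an orthonormal basis, so the distribution is uniform. $\Box$

\begin{theorem}\label{ring}
Each monoid $O_v$ has a unique addition such that $\psi_v((x+x')y)=\psi_v(xy)\psi_v(x'y)$ for all $x,x',y$. It makes $O_v$ a commutative ring with zero element $0$. In the product ring $O$, the subset $k=C_1$ is a subfield and every $C_a$ is a $k$-subspace. The number $q$ is a power of $|k|$.
\end{theorem}

\noindent \emph{Proof.}\
Choose $A\subseteq S\setminus\{v\}$ minimal with $N_A\geq2g+N_v$, and let $B=S\setminus(A\cup\{v\})$. Then $N_A<2g+2\delta$, so also $N_B\geq2g+N_v$. Fix a class $a$ of degree $2g-1+N_v$. For $\sigma\in\Gamma(a)$, write $\res\sigma=(\sigma_v,\sigma_A,\sigma_B)$.

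Let $x\in O_v$ and $E=\sum_{v'\in B}n_{v'}v'$. The class $\omega/(a[E])$ has degree $N_A-1\geq2g-1+N_v$. By Lemma \ref{dual}(c), some element of $\Gamma(\omega/(a[E]))$ has residue $x$ at $v$. Multiplying it by the section $(1,E)$, we obtain an element $(x,y_A,0)$ of $C_{\omega/a}$. In the same way, for $x'\in O_v$ we obtain an element $(x',0,y_B)$ of $C_{\omega/a}$. By Lemma \ref{dual}(a),
$$ \bar{\psi_v(x\sigma_v)}=\psi_A(y_A\sigma_A)\quad\mbox{and}\quad\bar{\psi_v(x'\sigma_v)}=\psi_B(y_B\sigma_B)\qquad\mbox{for all }\sigma\in\Gamma(a). $$
Since $\sigma_v$ is uniformly distributed, we find for every $x''\in O_v$ that
$$ \int\psi_v(x''\xi)\,\bar{\psi_v(x\xi)\psi_v(x'\xi)}\,d\nu_v(\xi)=\frac{1}{|\Gamma(a)|}\sum_{\sigma\in\Gamma(a)}\psi\big((x'',y_A,y_B)\res\sigma\big)\in\{0,1\}. $$
Thus the function $\psi_v(x\,\cdot)\psi_v(x'\,\cdot)$, which has norm one, has all its coordinates equal to $0$ or $1$ in the orthonormal basis $(\psi_v(x''\,\cdot))_{x''}$. It therefore equals $\psi_v(x''\,\cdot)$ for exactly one $x''$, and we set $x+x'=x''$.

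A non-empty finite set of unimodular functions that is closed under multiplication is a group. So $(O_v,+)$ is an abelian group, with neutral element $0$. Replacing $y$ by $\xi y$ in the defining identity gives $(x+x')\xi=x\xi+x'\xi$, so $O_v$ is a ring. By Lemma \ref{dual}(a), each $C_a$ is an annihilator, hence an additive subgroup. So $k=W\cup\{0\}$ is a field and each $C_a$ is a $k$-subspace. Finally, for classes of degree $2g-1$ and $2g$ these subspaces have $q^g$ and $q^{g+1}$ elements, so $q$ is a power of $|k|$. $\Box$

\section{Proof of Theorem \ref{main}}\label{curve}

We do not yet know that $|k|=q$. We therefore define the \emph{dimension} of a finite $k$-vector space $M$ as $\dim M=\log_q|M|$, and normalize Euler characteristics and degrees of closed points in the same way.

For $\deg b<N$, we make $\Gamma(b)$ into a $k$-vector space through its bijection with $C_b$. Multiplication of sections is then bilinear as long as the total degree is less than $N$. Write $x_E$ for the section $(1,E)$. The subspace $\Gamma(b;E)=x_E\Gamma(b/[E])$ of $\Gamma(b)$ consists of $0$ and the sections whose divisor is at least $E$.

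\begin{lemma}\label{gcd} Let $\deg b<N$.
\begin{enumerate}
\item[\textup{(a)}] If $\deg b>2g-2+\deg\max(E,E')$, then $\Gamma(b;E)+\Gamma(b;E')=\Gamma(b;\min(E,E'))$.
\item[\textup{(b)}] If $\deg b>8g$ and $2g\leq\deg c\leq3g$, then $\Gamma(b)$ is spanned by $\Gamma(c)\Gamma(b/c)$.
\end{enumerate}
\end{lemma}

\noindent \emph{Proof.}\
The two summands in (a) intersect in $\Gamma(b;\max(E,E'))$, so both sides have the same dimension by \eqref{RR}.

For (b), we first show that no prime $v$ divides all sections of class $c$. Otherwise $\ell(c/[v])=\ell(c)=\deg c+1-g>g$, and \eqref{RR} gives $\ell(\kappa[v]/c)>0$. Multiplication by a section of class $\kappa[v]/c$ then embeds $\Gamma(c/[v])$ in $\Gamma(\kappa)$. This is impossible, as $\ell(\kappa)=g-1+\ell(1)\leq g$. Now add up the spaces $\sigma\Gamma(b/c)$, for the sections $\sigma$ of class $c$, one at a time using (a). The maxima that occur have degree at most $6g$, and the final minimum is $0$. $\Box$

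\medskip

A class of degree $g+1$ has $\ell\geq2$, so it has two non-proportional sections. Removing their common factor gives non-proportional sections $s,t$ with disjoint divisors and a common class $\lambda$, of degree $e$ with $1\leq e\leq g+1$. We fix an integer $n$ with $8g<ne\leq9g+1$; note that $ne<N$.

\begin{lemma}\label{extend}
There is a commutative $G$-graded $k$-algebra $F$ that agrees with $\bigoplus_b\Gamma(b)$ in degrees less than $N$, and is free over the polynomial ring $k[s,t]$ on finitely many homogeneous elements of degree at most $4g$. It satisfies $\dim F_b=\ell(b)$ for all $b$, and $\res$ extends to a ring homomorphism $F\to O$ with $\res F_b\subseteq C_b$.
\end{lemma}

\noindent \emph{Proof.}\
Let $R=\bigoplus_{\deg b<N}\Gamma(b)$, where products of degree at least $N$ are set to zero. For $\deg b<N$, the Koszul complex of $(s,t)$,
$$ 0\to\Gamma(b/\lambda^2)\to\Gamma(b/\lambda)^2\to\Gamma(b), $$
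is exact. Indeed, since $s$ and $t$ are coprime, $s\sigma=t\sigma'$ implies that $\sigma=t\sigma''$ and $\sigma'=s\sigma''$ for some $\sigma''$. So $\mathrm{Tor}_1^{k[s,t]}(R,k)$ vanishes in degrees less than $N$, and in those degrees the part of class $b$ of $R/(s,t)R$ has dimension
\begin{equation}\label{diff} \ell(b)-2\ell(b/\lambda)+\ell(b/\lambda^2). \end{equation}
This expression is zero for $\deg b>2g-2+2e$, hence for $\deg b>4g$.

Lift a homogeneous basis of $R/(s,t)R$ to $R$, and let $F$ be the free graded $k[s,t]$-module on these lifts. The map $F\to R$ is onto. Its kernel $J$ satisfies $J/(s,t)J=\mathrm{Tor}_1^{k[s,t]}(R,k)$, so $J$ vanishes in degrees less than $N$. Both $\dim F_b$ and $\ell(b)$ vanish in negative degrees and have the second difference \eqref{diff} for every $b$, so they are equal.

Define the product of two generators of $F$ as their product in $R$, which has degree at most $8g$, and extend this $k[s,t]$-bilinearly. Then $F\to R$ is multiplicative. The ring axioms need only be checked on at most three generators at a time. They hold there because $12g<N$. Likewise, the $k[s,t]$-linear extension of $\res$ from the generators agrees with $\res$ in degrees less than $N$, and so is multiplicative. It maps $F_b$ into $C_b$, because $C_b$ is a subspace and $C_aC_{a'}\subseteq C_{aa'}$. $\Box$

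\medskip

Let $X$ be the scheme glued from $\Spec F[1/s]_1$ and $\Spec F[1/t]_1$, where the index denotes the part of class $1\in G$. It is finite and flat over $\PP^1_k$, and the coordinate ring of the fibre over a rational point has dimension $e$. In particular, $X$ has no embedded points, and each of its irreducible components meets each fibre.

The modules $F[1/s]_b$ and $F[1/t]_b$ define a coherent sheaf $\cL_b$ on $X$. Every coset of $\lambda^{\Z}$ contains a class $c$ with $2g\leq\deg c\leq3g$. By Lemma \ref{gcd}(b), $s^n$ and $t^n$ lie in the span of $F_cF_{\lambda^n/c}$. So in both localizations, and for every $b$, the unit element is a sum of products of elements of class $b$ and $1/b$. It follows that all $\cL_b$ are line bundles, and that multiplication gives $\cL_b\otimes\cL_{b'}\cong\cL_{bb'}$. Because $F$ is free over $k[s,t]$, we have
$$ H^0(X,\cL_b)=F_b. $$
The Euler characteristic of $\cL_{b\lambda^i}$ is linear in $i$ and equals $\ell(b\lambda^i)$ for large $i$. So that of $\cL_b$ is $\deg b+1-g$.

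\begin{lemma}\label{smooth}
We have $|k|=q$, the scheme $X$ is a curve of genus $g$ over $k$, and $b\mapsto\cL_b$ is a degree-preserving surjection $G\to\Pic(X)$ whose kernel is the image of $U$.
\end{lemma}

\noindent \emph{Proof.}\
Let $v$ be a prime with $d_v\leq4g+1$, and let $Z_v\subseteq X$ be the zero scheme of $x_v$. We claim that $Z_v$ is a regular closed point of degree $d_v$. By symmetry, assume that $v$ does not divide $s$. Lemma \ref{gcd}(a) gives $t^n\in x_vF+sF$, so $Z_v$ misses the fibre $s=0$. Hence $x_v$ vanishes on no component of $X$, and is not a zero divisor. Comparing Euler characteristics, we get $\dim H^0(\cO_{Z_v})=d_v$.

Take $b$ of degree $2g-1+d_v\leq6g$. The restriction map $\Gamma(b)\to H^0(Z_v,\cL_b)$ has kernel $\Gamma(b;v)$, of codimension $d_v$, so it is onto. If two sections of class $b$ are not divisible by $v$, then neither is their product. Since $2\deg b<N$, the product has non-zero restriction to $Z_v$. As $\cL_b$ is trivial on the finite scheme $Z_v$, the ring $H^0(\cO_{Z_v})$ has no zero divisors, and is a field. So $Z_v$ is a closed point whose maximal ideal is generated by $x_v$, which proves the claim.

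Conversely, let $y$ be a closed point of degree at most $3g+1$. A class $b$ of degree $\lfloor\deg y\rfloor+g$ has $\ell(b)>\deg y$, so some section of class $b$ vanishes at $y$. This section is a product of an invertible section $(u,0)$ and sections $x_v$ with $d_v\leq4g+1$. Hence $y$ is one of the points $Z_v$, and is regular.

Every component of $X$ contains a point of the fibre $s=0$, of degree at most $e\leq g+1$. So $X$ is generically reduced, hence reduced. Let $X'$ be its normalization. As $X'$ has the same rank as $X$ over $\PP^1$, we have $\dim H^0(\cO_{X'})\leq e$. Comparing Euler characteristics gives
$$ \dim H^0(\cO_{X'}/\cO_X)\leq e+g-1\leq2g. $$
A singular point would thus have degree at most $2g$, so there is none. Since $H^0(\cO_X)=F_1=k$, the scheme $X$ is a curve over $k$.

Write $q=|k|^\gamma$. The genus $g_X$ of $X$ satisfies $g_X-1=\gamma(g-1)$. By F.~K.~Schmidt's theorem, a curve over a finite field has a divisor of degree one (\cite{Sti}, Cor.~5.1.11). So $\Pic(X)$ is generated by the classes of degree $g_X$ and $g_X+1$ over $k$. These are effective, and have degree at most $g+1$ in our normalization. Hence $\Pic(X)$ is generated by points $Z_v$. Such a point has class $\cL_{[v]}$ and degree $\gamma d_v$ over $k$. This proves that $\gamma=1$ and that $G\to\Pic(X)$ is onto. The formula for the Euler characteristic gives $\deg\cL_b=\deg b$. Finally, $\cL_b$ is trivial if and only if $\deg b=0$ and $\Gamma(b)\neq\{0\}$, that is, if and only if $b$ lies in the image of $U$. $\Box$

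\begin{lemma}\label{ident}
The class system comes from $X$ and an effective divisor on it.
\end{lemma}

\noindent \emph{Proof.}\
Send an effective divisor $E$ of the system, of degree less than $N$, to the zero divisor of $x_E$ on $X$. This map is additive and preserves degrees. By Lemma \ref{smooth} and the equality $H^0(X,\cL_b)=\Gamma(b)$, every effective divisor of degree less than $N$ on $X$ is cut out by a section, which is unique up to $U$. So the map is a bijection in degrees less than $N$, and it identifies the primes of those degrees with the closed points. In particular, we may view $\fm$ as a divisor on $X$.

Let $v\in S$, and assume by symmetry that $v$ does not divide $s$. Then $\res$ induces a ring homomorphism $F[1/s]\to O_v$. This defines a morphism $\iota\colon\Spec O_v\to X$ and maps $\iota^*\cL_b\to O_v$. The latter are compatible with tensor products, so they are isomorphisms. The ring $O_v$ is local, as each of its elements is a unit or nilpotent. By Lemma \ref{dual}(c), $H^0(X,\cL_b)\to O_v$ is onto for $\deg b=2g-1+N_v$, so $\iota$ is a closed immersion. Its image lies in the subscheme $n_vv$, because $x_v^{n_v}$ maps to $0$. Both schemes carry $q^{N_v}$ functions, so they coincide.

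Hence $O=H^0(\cO_\fm)$ and $U=O^*$, and $\pi_v$ generates the maximal ideal of $O_v$. For $j\geq1$, the group $U_v^j$ is the stabilizer of $\pi_v^{n_v-j}$, so it equals $1+\pi_v^jO_v$.

The trivializations of the $\cL_b$ along $\fm$ define a homomorphism $G\to\Pic(X,\fm)$. A section $\sigma=(u,E)$ of degree less than $N$ is a global section of $\cL_{[\sigma]}$ with divisor $E$ and value $\res\sigma$ on $\fm$. So the homomorphism sends the class of $u\in U$ to that of the unit idele $u$, and for $d_v<N$ it sends $[v]$ to the class of a uniformizer at $v$. Both groups are extensions of $\Pic(X)$ by $U/k^*$, so it is an isomorphism.

It remains to match the primes of degree at least $N$. For any $b$, the restriction map $F_b=H^0(X,\cL_b)\to O$ has image in $C_b$, and its kernel is isomorphic to $F_{b/[\fm]}$. By Lemmas \ref{extend} and \ref{dual}(b), the image is all of $C_b$, and the fibres have the same size as those of $\Gamma(b)\to C_b$. In particular, $F_b$ and $\Gamma(b)$ have equally many elements of residue $1$. These correspond to the effective divisors of class $b$ that are prime to $\fm$, on $X$ and in the system respectively. By induction on the degree, each class contains equally many closed points and primes outside $S$. $\Box$

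\begin{lemma}\label{unique}
The pair $(X,\fm)$ is unique up to Frobenius twist.
\end{lemma}

\noindent \emph{Proof.}\
Let $(X,\fm)$ be any pair from which the system comes. The monoid $O$ is then identified with $H^0(\cO_\fm)$, and $\Gamma(b)$ with the space of global sections of the line bundle $b$. The usual Poisson formula gives (P1) and (P2), where $\psi$ is an additive character and $\omega$ is the class of $\Omega_X(\fm)$ with any trivialization along $\fm$. These classes $\omega$ can be read off from the system, as those of degree $2g-2+N$ with $\ell(\omega/[\fm])=g$. For a second pair $(X',\fm')$ we may therefore use the same $\omega$, with a function $\psi'$.

By (P2), the functions $K_\xi$ of \eqref{kernel} are the same for $\psi$ and $\psi'$. The integral operator $I_\xi\colon L^2(\nu_B)\to L^2(\nu_A)$ with kernel $K_\xi$ sends $\bar{\psi_B(c\,\cdot)}$ to $\psi_v(c\xi)\psi_A(c\,\cdot)$ for $c\in k$, and it vanishes on the orthogonal complement of these functions. So the non-zero joint eigenvalues of the operators $I_0^*I_\xi$ are the functions $\xi\mapsto\psi_v(c\xi)$, for $c\in k$. Hence $\psi'_v=\psi_v(c\,\cdot)$ for some $c\in k^*$. By the uniqueness in Theorem \ref{ring}, the two curves induce the same addition on $O$, and so the same ring $R$ in the proof of Lemma \ref{extend}.

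For either curve, the sum over $b\in G$ of the spaces of global sections is a ring, and it is free over $k[s,t]$ because vector bundles on $\PP^1$ split. By \eqref{diff}, its generators have degree at most $4g$, so it is the ring $F$. Both pairs are thus isomorphic, as schemes, to the one constructed above. $\Box$

\medskip

Lemmas \ref{pos}, \ref{smooth}, \ref{ident} and \ref{unique} together prove Theorem \ref{main}.

\section{Adelic version of Theorem \ref{lser}}

We conclude with the family of all Dirichlet $L$-series, which is the invariant considered in \cite{C}. Let $G$ be a locally compact abelian group with a continuous surjection $\deg\colon G\to\Z$ whose kernel $G^0$ is profinite. Suppose given infinitely many primes $v$ with classes $[v]$ as before, and for \emph{every} prime a descending chain of closed subgroups $U_v^j\subseteq G^0$ $(j\geq0)$. For an effective divisor $\fm=\sum n_vv$, let $G_\fm$ be the closed subgroup generated by all $U_v^{n_v}$, including those with $n_v=0$. Assume that the $G_\fm$ are open and have trivial intersection. Each quotient $G/G_\fm$ is then a class system of modulus $\fm$.

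\begin{theorem}\label{adelic}
In this situation, the following are equivalent:
\begin{enumerate}
\item[\textup{(a)}] The number $q$ is a prime power, and $G$ is the idele class group of a curve $X$ over $\F_q$, in such a way that the primes are the closed points, the $[v]$ are classes of uniformizers, and the $U_v^j$ are the local unit groups.
\item[\textup{(b)}] The system $G/G_\fm$ is extremal for every $\fm$ that involves at least three primes.
\end{enumerate}
\end{theorem}

\noindent \emph{Proof.}\
We saw in the introduction that (a) implies (b). Assume (b). All the systems $G/G_\fm$ have the same zeta function, hence the same $g$. Any modulus can be enlarged to one with at least five primes for which all $N_v$ are equal and at least $12g$. So there is a cofinal sequence $\fm_1\leq\fm_2\leq\cdots$ of moduli to which Theorem \ref{lser} applies, giving curves $X_i$. Passing to quotients, we see that $G/G_{\fm_1}$ comes from every $X_i$. By uniqueness, all $X_i$ are isomorphic as schemes to one curve $X$.

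For each $i$, consider the isomorphisms of $G/G_{\fm_i}$ with a class system of $X$. Of each, retain only the group isomorphism and the map from the support of $\fm_i$ to the closed points of $X$. These data form a non-empty finite set, and passing to quotients makes the sets into an inverse system. Choose an element of the inverse limit. It gives a degree-preserving injection from the set of all primes to the set of closed points, which is a bijection because the zeta functions agree. The $\fm_i$ are therefore cofinal among the effective divisors on $X$, and we obtain an isomorphism from $G=\varprojlim G/G_{\fm_i}$ to the idele class group $\varprojlim\Pic(X,\fm_i)$. It has the required effect on $[v]$ and $U_v^j$ at each finite level, and by compactness also in the limit. $\Box$

\begin{thebibliography}{10}

\bibitem{AW}
Emil Artin and George Whaples, \emph{Axiomatic characterization of fields by the product formula for valuations}, Bull. Amer. Math. Soc. \textbf{51} (1945), 469--492.

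\bibitem{BV}
Jeremy Booher and Jos\'e Felipe Voloch, \emph{Recovering algebraic curves from $L$-functions of Hilbert class fields}, Res. Number Theory \textbf{6} (2020), Paper No.~43.

\bibitem{Booker}
Andrew~R. Booker, \emph{A converse theorem without root numbers}, Mathematika \textbf{65} (2019), 862--873.

\bibitem{CDH}
Benjamin Castle, Ishai Dan-Cohen, and Assaf Hasson, \emph{A curve and its abstract generalized Jacobian}, preprint arXiv:2605.09155, 2026.

\bibitem{C}
Gunther Cornelissen, \emph{Curves, dynamical systems, and weighted point counting}, Proc. Natl. Acad. Sci. USA \textbf{110} (2013), 9669--9673.

\bibitem{CdS}
Gunther Cornelissen, Bart de~Smit, Xin Li, Matilde Marcolli, and Harry Smit, \emph{Characterization of global fields by Dirichlet $L$-series}, Res. Number Theory \textbf{5} (2019), Paper No.~7.

\bibitem{HL}
Titus~W. Hilberdink and Michel~L. Lapidus, \emph{Beurling zeta functions, generalised primes, and fractal membranes}, Acta Appl. Math. \textbf{94} (2006), 21--48.

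\bibitem{Honda}
Taira Honda, \emph{Isogeny classes of abelian varieties over finite fields}, J. Math. Soc. Japan \textbf{20} (1968), 83--95.

\bibitem{HNR}
Everett~W. Howe, Enric Nart, and Christophe Ritzenthaler, \emph{Jacobians in isogeny classes of abelian surfaces over finite fields}, Ann. Inst. Fourier \textbf{59} (2009), 239--289.

\bibitem{Iwasawa}
Kenkichi Iwasawa, \emph{On the rings of valuation vectors}, Ann. of Math. (2) \textbf{57} (1953), 331--356.

\bibitem{Snowden}
Andrew Snowden, \emph{A characterization of Jacobi sums}, preprint arXiv:2411.15011, 2024.

\bibitem{Sti}
Henning Stichtenoth, \emph{Algebraic function fields and codes}, second ed., Graduate Texts in Mathematics, vol. 254, Springer-Verlag, Berlin, 2009.

\bibitem{Tate}
John Tate, \emph{Endomorphisms of abelian varieties over finite fields}, Invent. Math. \textbf{2} (1966), 134--144.

\bibitem{Thesis}
John Tate, \emph{Fourier analysis in number fields and Hecke's zeta-functions}, Algebraic Number Theory (J.~W.~S. Cassels and A.~Fr\"ohlich, eds.), Academic Press, London, 1967, pp.~305--347.

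\bibitem{BNT}
Andr\'e Weil, \emph{Basic number theory}, Grundlehren der mathematischen Wissenschaften, vol. 144, Springer-Verlag, Berlin, 1967.

\bibitem{Weil}
Andr\'e Weil, \emph{\"Uber die Bestimmung Dirichletscher Reihen durch Funktionalgleichungen}, Math. Ann. \textbf{168} (1967), 149--156.

\bibitem{Zilber}
Boris Zilber, \emph{A curve and its abstract Jacobian}, Int. Math. Res. Not. (2014), no.~5, 1425--1439.

\end{thebibliography}
\end{document}
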